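\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage[breaklinks]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbf{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\bangle}[1]{\left\langle #1 \right\rangle}

\begin{document}

\title{A short proof of the stable Bernstein theorem in $\mathbf{R}^{4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the theorem of Chodosh and Li that hyperplanes are the only complete, connected, two-sided, stable minimal immersions in $\mathbf{R}^{4}$. The proof applies the stability inequality to $|\nabla \log(1+tu)|$, where $u$ is a positive potential of finite energy, and lets $t\to\infty$.
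\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n}\to\RR^{n+1}$ be a two-sided minimal immersion without boundary, with second fundamental form $A$. It is called \emph{stable} when
\begin{equation}\label{eq:stable}
\int_M |A|^2 f^2 \leq \int_M |\nabla f|^2
\end{equation}
for all $f\in C^\infty_c(M)$ or, equivalently by approximation, for all $f$ in the space $C^{0,1}_c(M)$ of compactly supported Lipschitz functions. This paper gives a new proof of the following theorem.

\begin{theo}[Chodosh--Li \cite{CL}]\label{theo:bernstein}
If $M^{3}\to\RR^{4}$ is a complete, connected, two-sided, stable minimal immersion, then it maps $M$ isometrically onto a hyperplane.
\end{theo}

For surfaces in $\RR^3$ the analogous statement is due to do Carmo--Peng, Fischer-Colbrie--Schoen, and Pogorelov \cite{dCP,FCS,Pogorelov}. Schoen--Simon--Yau \cite{SSY} obtained Theorem \ref{theo:bernstein} assuming cubic volume growth. Chodosh and Li removed that assumption by applying Gauss--Bonnet, first on level sets of the Green's function \cite{CL} and later on $\mu$-bubbles \cite{CL:aniso}. See \cite{CLMS,Mazet,HLW} for hypersurfaces in $\RR^5$, $\RR^6$, and $\RR^7$.

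Several other proofs of Theorem \ref{theo:bernstein} are known. Catino--Mastrolia--Roncoroni \cite{CMR} change the metric conformally by a power of a positive Jacobi field and use comparison geometry in the new metric. The volume comparison proof of Hong--Wang \cite{HW} and the maximum principle proof of Lynch \cite{Lynch} use the same metric, and all three need its completeness or a quantitative substitute. The proof closest to ours is that of Cabr\'e--Catino--Mari--Mastrolia--Roncoroni \cite{CCMMR}. They reduce to bounded curvature by a blow-up, and deduce from the Michael--Simon inequality that the Green's function decays. Starting from the Cheng--Yau estimate, they then bound its gradient pointwise in terms of a positive supersolution of the Jacobi equation. They conclude with a weighted Schoen--Simon--Yau inequality and the co-area formula.

The proof below needs no blow-up, Sobolev inequality, Jacobi field, pointwise gradient estimate, comparison geometry, or information about the topology of $M$. It relies only on the Gauss and Codazzi equations, the identities of Bochner and Simons, and the classical theory of the Laplacian on bounded domains.

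\subsection{Idea of the proof of Theorem \ref{theo:bernstein}}
We use two consequences of stability. The first is the classical estimate of Schoen--Simon--Yau,
\begin{equation}\label{eq:SSY}
\int_M |A|^4 f^2 \leq 5\int_M |A|^2|\nabla f|^2 \qquad\text{for } f\in C^{0,1}_c(M)
\end{equation}
(Proposition \ref{prop:SSY}). The second is
\begin{equation}\label{eq:key}
\int_M |A|^2|\nabla \log v|^2 f^2 \leq 3\int_M |\nabla \log v|^2|\nabla f|^2,
\end{equation}
valid when $v>0$ is harmonic near $\supp f$ (Proposition \ref{prop:key}). The left side of \eqref{eq:key} is what one must control in order to use $\log v$ as a test function in \eqref{eq:SSY}.

If $M$ is not flat, stability provides a positive function $u$ of finite energy that is harmonic outside a compact set. We take $v=1+tu$. For each fixed $t>0$, the bound $|\nabla \log v|\leq t|\nabla u|$ lets us remove a cutoff at infinity without knowing anything about the growth of $M$. What remains on the right side of \eqref{eq:key} is an integral over a fixed compact set, and there we use $|\nabla\log v|\leq|\nabla \log u|$, which does not involve $t$. Hence
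\[
\sup_{t>0}\int_M |A|^4\log^2(1+tu)<\infty,
\]
and this forces $A\equiv 0$.

\begin{rema}
The ingredients have well-known sources. Testing stability with the gradient of a harmonic function is an idea of Schoen--Yau \cite{SY}. Inserting a logarithmic function of the Green's function into a Schoen--Simon--Yau inequality is the last step of both \cite{CL} and \cite{CCMMR}. The pointwise inequality \eqref{eq:subsolution} behind \eqref{eq:key} is the three-dimensional case of the computation of Yau and Cheng--Yau \cite{Yau,ChengYau}. Subsolutions of this kind appear in \cite{Colding,Carron}, and \eqref{eq:subsolution} is also an instance of the rule for combining sub- and supersolutions in \cite{CCMMR}. What appears to be new is the application of \eqref{eq:key} to the family $1+tu$, which replaces every estimate on the geometry of $M$ at infinity.
\end{rema}

\subsection{Organization of the paper}
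Section \ref{sec:potential} constructs $u$, Section \ref{sec:bochner} establishes \eqref{eq:key}, and Section \ref{sec:proof} deduces Theorem \ref{theo:bernstein}. For completeness, Appendix \ref{app:SSY} gives the short proof of \eqref{eq:SSY}. From now on, $M^3\to\RR^4$ satisfies the hypotheses of Theorem \ref{theo:bernstein}.

\section{A finite energy potential on a stable minimal hypersurface}\label{sec:potential}

The following is the usual construction of a Green's function by exhaustion, with a smooth source in place of the pole.

\begin{prop}\label{prop:potential}
If $A\not\equiv0$, there is a positive function $u\in C^\infty(M)$, harmonic outside a compact set, such that
\[
\int_M |\nabla u|^2<\infty \qquad\text{and}\qquad \int_M |A|^2u^2<\infty .
\]
\end{prop}

\begin{proof}
Fix $\chi\in C^\infty_c(M)$ with $0\leq\chi\leq|A|^2$ and $\chi\not\equiv0$. The manifold $M$ is non-compact, since otherwise $f=1$ would violate \eqref{eq:stable}. Exhaust it by connected, smooth, pre-compact open sets $\Omega_1\Subset\Omega_2\Subset\cdots$ containing $\supp\chi$, and solve
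\[
\Delta u_i=-\chi \ \text{ in }\Omega_i,\qquad u_i=0 \ \text{ on }\partial\Omega_i .
\]
The maximum principle gives $0<u_i\leq u_{i+1}$ in $\Omega_i$. Extended by zero, $u_i$ lies in $C^{0,1}_c(M)$. Integration by parts and \eqref{eq:stable} give
\[
\int_M|\nabla u_i|^2=\int_M\chi u_i\leq\frac12\int_M\chi+\frac12\int_M|A|^2u_i^2\leq\frac12\int_M\chi+\frac12\int_M|\nabla u_i|^2 ,
\]
and therefore
\begin{equation}\label{eq:energy}
\int_M|A|^2u_i^2\leq\int_M|\nabla u_i|^2\leq\int_M\chi .
\end{equation}
For fixed $k$, the functions $u_i-u_k$, $i\geq k$, form an increasing sequence of harmonic functions on $\Omega_k$. By Harnack's principle, this sequence either converges in $C^\infty_{\mathrm{loc}}(\Omega_k)$ or tends to infinity everywhere in $\Omega_k$. The second alternative contradicts \eqref{eq:energy}. Thus $u_i$ converges in $C^\infty_{\mathrm{loc}}(M)$ to a positive solution $u$ of $\Delta u=-\chi$. The two integral bounds follow from \eqref{eq:energy} and Fatou's lemma.
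\end{proof}

\section{The Bochner formula and stability}\label{sec:bochner}

We first record a standard reformulation of \eqref{eq:stable}.

\begin{lemm}\label{lemm:stable}
Let $z=|T|$, where $T$ is a smooth tensor field on $M$. For $f\in C^{0,1}_c(M)$,
\[
\int_{\{z>0\}}\left(z\Delta z+|A|^2z^2\right)f^2\leq\int_M z^2|\nabla f|^2 .
\]
\end{lemm}

\begin{proof}
The function $z$ is locally Lipschitz and $z^2$ is smooth. We may therefore use $zf$ in \eqref{eq:stable} and integrate by parts:
\begin{align*}
\int_M|A|^2z^2f^2
&\leq\int_M z^2|\nabla f|^2+|\nabla z|^2f^2+\tfrac12\bangle{\nabla z^2,\nabla f^2}\\
&=\int_M z^2|\nabla f|^2-\left(\tfrac12\Delta z^2-|\nabla z|^2\right)f^2 .
\end{align*}
On $\{z>0\}$ the expression in parentheses equals $z\Delta z$. Every zero of $z$ is a minimum, so at such a point $\Delta z^2\geq0$, and $\nabla z=0$ if it exists. The expression is thus non-negative almost everywhere on $\{z=0\}$, and the lemma follows.
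\end{proof}

\begin{prop}\label{prop:key}
Let $f\in C^{0,1}_c(M)$, and let $v\in C^\infty(M)$ be a positive function that is harmonic in a neighborhood of $\supp f$. Then \eqref{eq:key} holds.
\end{prop}

\begin{proof}
Put $h=\log v$ and $z=|\nabla h|$, so that $\Delta h=-z^2$ near $\supp f$. At a point of $\supp f$ where $z>0$, choose an orthonormal basis with $e_1=\nabla h/z$ and write $h_{ij}=D^2h(e_i,e_j)$. Then
\[
|\nabla z|^2=h_{11}^2+h_{12}^2+h_{13}^2,\qquad
\bangle{\nabla h,\nabla\Delta h}=-2z^2h_{11},
\]
and $h_{22}+h_{33}=-(z^2+h_{11})$. The Bochner formula gives
\begin{align*}
z\Delta z
&=|D^2h|^2-|\nabla z|^2+\bangle{\nabla h,\nabla\Delta h}+\Ric(\nabla h,\nabla h)\\
&\geq h_{22}^2+h_{33}^2-2z^2h_{11}+\Ric(\nabla h,\nabla h)\\
&\geq\tfrac12(z^2+h_{11})^2-2z^2h_{11}+\Ric(\nabla h,\nabla h)\\
&=\tfrac12(z^2-h_{11})^2+\Ric(\nabla h,\nabla h).
\end{align*}
By the Gauss equation and minimality, the eigenvalues of $\Ric$ are $-\kappa_i^2$, where $\kappa_1,\kappa_2,\kappa_3$ are the principal curvatures. We have $\kappa_1^2=(\kappa_2+\kappa_3)^2\leq2(|A|^2-\kappa_1^2)$, so $\kappa_1^2\leq\frac23|A|^2$, and likewise for $\kappa_2$ and $\kappa_3$. Hence
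\begin{equation}\label{eq:subsolution}
z\Delta z\geq\Ric(\nabla h,\nabla h)\geq-\tfrac23|A|^2z^2 .
\end{equation}
Thus $z\Delta z+|A|^2z^2\geq\frac13|A|^2z^2$ on $\{z>0\}\cap\supp f$, and Lemma \ref{lemm:stable} gives \eqref{eq:key}.
\end{proof}

\begin{rema}
This is the step that restricts the dimension. For $v=|x|^{2-n}$ on $\RR^n\setminus\{0\}$, the function $|\nabla\log v|=(n-2)|x|^{-1}$ is harmonic when $n=3$ and strictly superharmonic when $n\geq4$. So \eqref{eq:subsolution} fails in higher dimensions, even on a hyperplane.
\end{rema}

\section{Proof of Theorem \ref{theo:bernstein}}\label{sec:proof}

Suppose that $A\not\equiv0$, and let $u$ be given by Proposition \ref{prop:potential}. For $t>0$ set $h_t=\log(1+tu)$. Then
\begin{equation}\label{eq:ht}
0<h_t\leq tu,\qquad|\nabla h_t|\leq t|\nabla u|,\qquad|\nabla h_t|\leq|\nabla\log u| .
\end{equation}
Fix $p\in M$, let $B_R$ be the open intrinsic ball of radius $R$ about $p$, and define
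\[
\eta_R=\min\left\{1,\max\left\{0,\,2-R^{-1}d_M(p,\cdot)\right\}\right\}.
\]
This function equals $1$ on $B_R$, vanishes outside $B_{2R}$, and satisfies $|\nabla\eta_R|\leq R^{-1}$. Its support is compact because $M$ is complete. Fix $r>0$ so that $\supp\Delta u\subset B_r$.

For $R>2r$, the function $f=\eta_R-\eta_r$ vanishes on $B_r$ and equals $1$ on $B_R\setminus B_{2r}$. Apply Proposition \ref{prop:key} with this $f$ and with $v=1+tu$. By \eqref{eq:ht},
\[
\int_{B_R\setminus B_{2r}}|A|^2|\nabla h_t|^2
\leq\frac{3}{r^2}\int_{B_{2r}}|\nabla\log u|^2+\frac{3t^2}{R^2}\int_M|\nabla u|^2 .
\]
Let $R\to\infty$ with $t$ fixed, so that the last term tends to zero. Adding the integral over $B_{2r}$ and using \eqref{eq:ht} once more, we obtain
\begin{equation}\label{eq:uniform}
\int_M|A|^2|\nabla h_t|^2\leq\Lambda:=\int_{B_{2r}}\left(|A|^2+3r^{-2}\right)|\nabla\log u|^2 .
\end{equation}
The constant $\Lambda$ does not depend on $t$, and it is finite since $u$ is smooth and positive.

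Next take $f=\eta_Rh_t$ in \eqref{eq:SSY}. By \eqref{eq:ht} and \eqref{eq:uniform},
\[
\int_{B_R}|A|^4h_t^2
\leq10\int_M|A|^2\left(|\nabla h_t|^2+h_t^2|\nabla\eta_R|^2\right)
\leq10\Lambda+\frac{10t^2}{R^2}\int_M|A|^2u^2 .
\]
Letting $R\to\infty$, again with $t$ fixed, gives
\[
\int_M|A|^4\log^2(1+tu)\leq10\Lambda\qquad\text{for every }t>0 .
\]
Since $u>0$ and $A\not\equiv0$, the left side tends to infinity with $t$, by monotone convergence. This contradiction shows that $A\equiv0$.

It follows that the unit normal is constant, so the image of $M$ lies in a hyperplane. As $M$ is complete, the immersion is a Riemannian covering of this hyperplane, and hence an isometry onto it. \qed

\appendix

\section{The Schoen--Simon--Yau $L^4$ estimate}\label{app:SSY}

The estimate and the argument below are from \cite{SSY}. We use Simons' identity \cite{Simons}, which states that every minimal hypersurface in Euclidean space satisfies
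\begin{equation}\label{eq:simons}
\tfrac12\Delta|A|^2=|\nabla A|^2-|A|^4 .
\end{equation}

\begin{prop}\label{prop:SSY}
Inequality \eqref{eq:SSY} holds for every $f\in C^{0,1}_c(M)$.
\end{prop}

\begin{proof}
Put $z=|A|$. At a point where $z>0$, choose an orthonormal basis diagonalizing $A$. The components $A_{ijk}$ of $\nabla A$ are totally symmetric, by the Codazzi equation. Set
\[
P=\sum_kA_{kkk}^2,\qquad Q=\sum_k\sum_{i\neq k}A_{iik}^2 .
\]
Minimality gives $A_{kkk}=-\sum_{i\neq k}A_{iik}$, so $P\leq2Q$. Since $z\nabla_kz=\sum_iA_{ii}A_{iik}$, Cauchy--Schwarz gives $|\nabla z|^2\leq P+Q$. Therefore
\[
|\nabla A|^2\geq P+3Q\geq\tfrac53(P+Q)\geq\tfrac53|\nabla z|^2 .
\]
Together with \eqref{eq:simons}, this shows that
\[
z\Delta z+|A|^2z^2=|\nabla A|^2-|\nabla z|^2\geq\tfrac23|\nabla z|^2\qquad\text{on }\{z>0\}.
\]
As $\nabla z=0$ almost everywhere on $\{z=0\}$, Lemma \ref{lemm:stable} yields
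\[
\int_M|\nabla z|^2f^2\leq\frac32\int_Mz^2|\nabla f|^2 .
\]
Using $zf$ in \eqref{eq:stable} once more, we conclude that
\[
\int_M|A|^4f^2\leq2\int_M|\nabla z|^2f^2+2\int_Mz^2|\nabla f|^2\leq5\int_M|A|^2|\nabla f|^2 .\qedhere
\]
\end{proof}

\end{document}
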